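\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools,stmaryrd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
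\newcommand{\eps}{\varepsilon}
\newcommand{\heq}{h_{\rm eq}}
\newcommand{\ap}{{\rm app}}
\newcommand{\uloc}{{\rm ul}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[From the Euler equations to OWC and floating body models]
{From the Euler equations to the nonlinear shallow water models of oscillating water columns and floating bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nonlinear shallow water model of an oscillating water column (OWC), transmission conditions included, is the shallow water limit of the free surface Euler equations with surface tension. The same holds for the model of a freely heaving body with vertical side-walls. The wave amplitude is independent of the shallowness parameter $\mu$. We assume that the flow is subcritical and that the discharge stays below a threshold proportional to the minimal speed of capillary-gravity waves. The Euler solution generated from rest by a given surface pressure then exists, for small $\mu$, on any compact time interval on which the solution of the model is smooth. The error in $L^2$ is of order $\mu^{1/4}$, and this rate is optimal. Without surface tension, we show that uniformly regular flows passing under the structure have a linearized evolution of norm at least $c\exp(c/\sqrt\mu)$.
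\end{abstract}
\maketitle

\section{Introduction}

\subsection{General settings}
An oscillating water column is a chamber, open to the sea below a partially immersed wall, in which the rise and fall of the water drives air through a turbine. Nonlinear models for such devices, and for floating bodies, follow the approach of Lannes \cite{Lan17}: the waves obey depth-averaged equations and the structure acts as a constraint. When the side-walls are vertical, the result is a transmission problem coupled with ordinary differential equations. Local well-posedness is known for the nonlinear shallow water equations \cite{IL21,Boc20,IL23}, for a viscous version of them \cite{MSTT}, and for Boussinesq systems \cite{BLM,BL22}. Bocchi, He and Vergara-Hermosilla \cite{BHV} introduced an OWC model with a time-dependent air pressure and proved that it is locally well-posed. Further OWC models are studied in \cite{Boc26}.

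All these works start from the reduced equations. However, the long wave hypothesis fails at a side-wall. Within a distance comparable to the depth, the current comes to a stop at the surface and turns round a corner. The transmission condition that summarizes this region is obtained by postulating that energy is conserved. The rigorous derivation of such models from the full water waves equations is stated as an open problem in \cite[Section 1.1]{Pau26}.

Without a structure, the shallow water limit was justified for analytic data in \cite{KN} and in Sobolev spaces in \cite{AL08,Igu09}. With a floating body, the linearized Euler equations are well-posed \cite{LM24,LP25}. There are nonlinear local existence results with contact points, for instance \cite{ABZ,MW}, but they do not address the shallow water limit. The closest result that we know is due to Paulsen \cite{Pau26}, who derives a transmission problem for \emph{linear} waves over a submerged step.

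This article has three aims:
\begin{enumerate}
\item to solve the nonlinear Euler equations in the presence of an OWC or of a heaving body, on a time interval independent of the shallowness parameter;
\item to prove convergence to the nonlinear shallow water model, with the optimal rate;
\item to show that surface tension, although absent from the limit, is needed for uniform stability.
\end{enumerate}

\subsection{Main notations}
We use dimensionless variables. If $\mathsf d$ is a reference depth and $\mathsf l$ a reference wavelength, we set $\delta=\sqrt\mu=\mathsf d/\mathsf l$. Heights are measured in units of $\mathsf d$, the variable $x$ in units of $\mathsf l$, and time in units of $\mathsf l/\sqrt{g\mathsf d}$. The parameter $\beta$ is the surface tension coefficient divided by $g\mathsf d^2$ and by the density. It does not depend on $\delta$.

\subsubsection*{Notation of domains}
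\begin{itemize}
\item[-] The tank is $\cT=(-L,l)$. The structure lies above $\cI=(-r,r)$, with $0<r<\min(l,L)$. The free surface lies above $\cE=\cE_-\cup\cE_+$, where $\cE_-=(-L,-r)$ and $\cE_+=(r,l)$ is the chamber.
\item[-] We set $X=x/\delta$ and $f_X=\delta\partial_xf$. We denote by $d(X)$ the distance, in the variable $X$, to the set $\partial\cE=\{-L,-r,r,l\}$.
\item[-] Integrals over $\cT,\cE,\cI$ are taken with respect to $dx$. Gradients and integrals in two-dimensional domains use $X$ and the vertical variable.
\end{itemize}

\subsubsection*{Functions and constants}
\begin{itemize}
\item[-] $h(t,x)$ is the fluid height. On $\cI$ it equals $h_w(t)$, the height of the flat bottom of the structure. At rest $h=\heq$, which equals $H$ on $\cE$ and $H_w\in(0,H)$ on $\cI$.
\item[-] $q(t,x)$ is the horizontal discharge, and $U=(h,q)$.
\item[-] $P(t)$ is the excess air pressure in the chamber, and $\gamma_1,\gamma_2\geq0$ are the constants of the device. A given surface pressure $p(t,x)$ on $\cE$ serves as a wave maker.
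\item[-] $\llbracket f\rrbracket=f(r)-f(-r)$ and $\langle f\rangle=\frac12(f(r)+f(-r))$, with traces taken from $\cE$. We set $q_i=\langle q\rangle$. A dot denotes a time derivative.
\end{itemize}

\subsubsection*{Spaces and norms}
\begin{itemize}
\item[-] $|f|_*$ is the $C^{1/4}$ norm \emph{in the variable $X$}, taken separately on each of the intervals $\cE_-,\cI,\cE_+$ on which $f$ is defined.
\item[-] $\|f\|_{\uloc}$ is the supremum of the $L^2(dX)$ norms of $f$ on the subintervals of $\cE$ of length one in $X$.
\item[-] $\cY$ is the space of pairs $W=(\xi,\varphi)$ of class $C^{1,1/4}$ on $\overline{\cE_\pm}$ with the following properties: $\xi_X=0$ on $\partial\cE$; $\xi$ equals a constant $\xi_w$ on $\cI$; $\varphi$ is continuous on $\overline\cT$, affine on $\cI$ and zero on $\partial\cT$. Its norm is $\|W\|_\cY=\|W\|_\infty+|W_X|_*$.
\end{itemize}

\subsection{Main techniques and novelties}
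The fluid occupies $\Omega_h=\{(X,z):\delta X\in\cT,\ 0<z<h\}$, where $h=h_w$ at $x=\pm r$. Its velocity is $\nabla\phi$, its discharge is $q=\int_0^h\phi_X\,dz$, and its pressure is
\[
\mathsf P=-\delta\partial_t\phi-\tfrac12|\nabla\phi|^2-(z-H).
\]
With $\kappa(h)=\partial_X\big(h_X/\sqrt{1+h_X^2}\big)$, the \emph{Euler system} is
\begin{equation}\label{euler}
\begin{cases}
\Delta\phi=0&\text{in }\Omega_h,\\
\partial_n\phi=0&\text{on the bottom and the vertical walls},\\
\delta\partial_th=\phi_z-h_X\phi_X&\text{at }z=h,\ x\in\cE\cup\cI,\\
\mathsf P=p+P\mathbf 1_{\cE_+}-\beta\kappa(h)&\text{at }z=h,\ x\in\cE,\\
h_X=0&\text{on }\partial\cE,\\
\dot P=-\gamma_1P+\gamma_2\,q(t,r).
\end{cases}
\end{equation}
Thus the contact points slide freely and the contact angles are right angles. The structure is either \emph{fixed}, with $h_w=H_w$, or \emph{floating}. In the second case the system includes Newton's law
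\begin{equation}\label{newton}
\delta^2\mathfrak m\,\ddot h_w=\int_\cI\mathsf P_{|z=h_w}-\mathfrak m,\qquad \mathfrak m=2r(H-H_w).
\end{equation}
Taking $\gamma_2=0$ removes the air chamber.

In the \emph{shallow water model}, $q$ is continuous and vanishes on $\partial\cT$. With $B^0=h-H+q^2/(2h^2)$, the equations are
\begin{equation}\label{model}
\begin{cases}
\partial_th+\partial_xq=0&\text{in }\cT,\\
\partial_t(q/h)+\partial_x(B^0+p)=0&\text{in }\cE,\\
\dfrac{d}{dt}\dfrac{2rq_i}{h_w}+\llbracket B^0+p\rrbracket+P=0,\\
\dot P=-\gamma_1P+\gamma_2\,q(t,r).
\end{cases}
\end{equation}
For a fixed structure and $p=0$, these are the equations and transmission conditions of \cite{BHV}. For a floating structure one adds
\begin{equation}\label{heave}
\frac{r^2}3\frac d{dt}\frac{\dot h_w}{h_w}+h_w-H_w+\frac{q_i^2+r^2\dot h_w^2/3}{2h_w^2}=\langle B^0+p\rangle+\frac P2 .
\end{equation}
This is the energy-conserving heave equation (compare \cite{MSTT,BL22}), without the inertia of the body, which is of order $\delta^2$.

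\begin{assumption}\label{ass}
The pair $U^0=(h^0,q^0)$ and the pressure $P^0$ solve the shallow water model on $(-\infty,T]$. These functions and $p$ are smooth, up to the boundary of each of the three intervals. For $t\le0$ one has $p=0$ and $(h^0,q^0,P^0)=(\heq,0,0)$. For some $c_0\in(0,1)$, the pair $U^0$ satisfies
\begin{equation}\label{depth}
h_w\ge c_0,\qquad h_w+c_0\le h\le c_0^{-1}\quad\text{on }\cE,
\end{equation}
\begin{equation}\label{subcrit}
1-q^2/h^3\ge c_0\quad\text{on }\cE.
\end{equation}
\end{assumption}

From now on $B^0$ is computed from $U^0$. Solutions of the Euler system are understood in the sense of Definition \ref{def-sol}.

\begin{theorem}\label{main}
For each $c_0\in(0,1)$ there is $c_*=c_*(c_0)>0$ with the following property. Let the structure be fixed or floating, let $\beta>0$, and suppose that Assumption \ref{ass} holds with
\begin{equation}\label{kelvin}
\sup|q^0|^2\le c_*\sqrt\beta .
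\end{equation}
Then there are $\delta_0,C>0$ such that the following holds for $0<\delta\le\delta_0$.
\begin{enumerate}
\item[(i)] The Euler system with the same pressure $p$ has a unique solution $(h^\delta,q^\delta,P^\delta)$ on $(-\infty,T]$ that is at rest for $t\le0$. It satisfies $\|U^\delta\|_\cY+\|\partial_tU^\delta\|_\cY\le C$.
\item[(ii)] For all $t\le T$,
\[
\|h^\delta-h^0\|_{L^2(\cT)}+\|q^\delta-q^0\|_{L^2(\cT)}+|P^\delta-P^0|\le C\sqrt\delta .
\]
In particular, the errors on $q_i$, $h_w$ and $\dot h_w$ are $O(\sqrt\delta)$.
\item[(iii)] If $q^0(t,r)\ne0$ or $q^0(t,-r)\ne0$, then
$\liminf_{\delta\to0}\delta^{-1/2}\|(h^\delta-h^0)(t)\|_{L^2(\cE)}>0$.
\end{enumerate}
\end{theorem}

No smallness is required of the derivatives of $U^0$, so $T$ may be arbitrarily close to a breaking time. The theorem also applies to the initial boundary value problem of \cite{BHV}, which is posed on $(-l,l)$ with a prescribed elevation at $x=-l$.

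\begin{corollary}\label{cor}
Let $(h^0,q^0,P^0)$ be a smooth solution of \eqref{model} on $[0,T]\times(-l,l)$, with a fixed structure, $p=0$, $q^0(t,l)=0$, and arbitrary initial and entry values. Assume \eqref{depth}, \eqref{subcrit} and $\sup|q^0|^2<c_*(c_0/2)\sqrt\beta$. Then there are $L>l$, a pressure $p$ supported in $x\le-l$ and, for small $\delta$, solutions of \eqref{euler} on $[0,T]$ that satisfy the estimate in Theorem \ref{main}(ii) on $(-l,l)$.
\end{corollary}

\begin{remark}
For any fixed $\beta>0$, condition \eqref{kelvin} allows waves of order one. If $\beta\ge c_*^{-2}c_0^{-6}$, it follows from \eqref{depth} and \eqref{subcrit}. The power of $\beta$ is the natural one. A uniform stream of depth $h$ and speed $v$ carries stationary waves of wavenumber $\nu$ when $1+\beta\nu^2=v^2\nu\coth(\nu h)$. For a subcritical stream, this equation has a root whenever $v^2\ge2\sqrt\beta$. The speed $(4\beta)^{1/4}$ is Kelvin's minimal wave speed, about $23$ cm/s for water, so for water the theorem concerns slow currents. Faster currents are expected to create short waves at the walls, as in the flows studied in \cite{TCV}, and the model ignores their energy. We prove no convergence statement in that regime, nor for $\beta=0$.
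\end{remark}

Our last result, Theorem \ref{unstable}, concerns $\beta=0$. At the wall that faces the current, the surface is compressed at a rate of order $1/\delta$. Short gravity waves cannot escape, and the linearized flow amplifies them by a factor $e^{c/\delta}$. Around the solutions of Theorem \ref{main}, by contrast, the linearized flow is bounded uniformly in $\delta$.

The main difficulty in Theorem \ref{main} is the wall layer, which has amplitude of order one and width $\delta$. Its $x$-derivatives are of order $1/\delta$, so they must not enter the growth rate of the energy. The proof has three ingredients.
\begin{itemize}
\item In the unknowns $(h,q)$, the Euler system and the model are Euler--Lagrange equations on the same space. The transmission condition is the natural boundary condition. Variational formulations are classical for water waves \cite{Miles}, and they were used for floating bodies in shallow water in \cite{MSTT,IW}.
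\item We differentiate only in time, and use the Hessian of the Lagrangian to build an energy. No negative power of $\delta$ appears. The use of time derivatives is a known tool for singular limits; see \cite{BM,BLM} and, for capillary-gravity waves, \cite{MG}.
\item The Hessian must have the right sign across the wall layer. We prove that \eqref{kelvin} makes the Lagrangian uniformly concave in the surface height. The same estimate recovers H\"older norms from the energy. We never have to construct the layer.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec-form} gives the variational form of both systems. Section \ref{sec-lag} contains the uniform estimates for the Lagrangian. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec-limit}, and the instability for $\beta=0$ in Section \ref{sec-unstable}. Three elementary estimates are collected in the Appendix.

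\section{Reformulation as a variational problem}\label{sec-form}

\subsection{The stream function}
A real pair $U=(h,q)\in\cY$ is \emph{admissible} if $0<h_w<\inf_\cE h$. Its stream function $\Psi$ is the harmonic function in $\Omega_h$ that vanishes on the bottom and equals $q(x)$ on the rest of the boundary. In particular, $\Psi$ is constant on each vertical wall. Since $\Omega_h$ is simply connected, the relation $\nabla\phi=(\Psi_z,-\Psi_X)$ defines $\phi$ up to a constant. The first two equations of \eqref{euler} then hold, and the third one becomes $\partial_th+\partial_xq=0$.

We flatten the domain without deforming it near the two corners of the structure. Take $a>0$ with $h_w>a$ and $h-h_w>a$ on $\overline\cE$. Let $\Omega$, with coordinates $(X,y)$, be the fluid domain of height $a$ over $\cI$ and $2a$ over $\cE$. Let $\theta$ be smooth and nondecreasing, with $\theta=0$ for $y\le a/4$ and $\theta=1$ for $y\ge a/2$. We set
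\[
Z(X,y)=y+\theta(y)(h_w-a)+\theta(y-a)(h-h_w-a).
\]
Then $Z_y\ge1$ and $(X,y)\mapsto(X,Z)$ maps $\Omega$ onto $\Omega_h$. The function $u=\Psi(X,Z)$ solves
\begin{equation}\label{ell}
\dv(A\nabla u)=0,\quad u-q\,\theta(y)\in H^1_0(\Omega),\qquad
A=\begin{pmatrix}Z_y&-Z_X\\-Z_X&(1+Z_X^2)/Z_y\end{pmatrix}.
\end{equation}
We shall use the two facts
\begin{equation}\label{Afacts}
A\nabla Z=e_2,\qquad A={\rm Id}\quad\text{outside }D:=\Omega\cap\{y<a/2\text{ or }y>5a/4\}.
\end{equation}
The set $D$ lies at distance at least $a/4$ from the corners of the structure.

Recall the local Schauder estimate for strongly elliptic systems \cite[Chapter 5]{GM}. It covers complex symmetric matrices $A\in C^{1/4}$ with positive definite real part. If $\dv(A\nabla w)=\dv F$ in a ball or a half-ball, then the $C^{1/4}$ norm of $\nabla w$ on the ball of half the radius is controlled by $\|\nabla w\|_{L^2}$, by $\|F\|_{C^{1/4}}$, and by the $C^{1,1/4}$ norm of the Dirichlet datum on the flat side.

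This estimate also applies to $u$ along the vertical walls, contact points included. Indeed, we extend $h$ evenly across the wall, and we extend $u$ minus its wall value oddly; compare \cite{ABZ}. The equation is preserved, and the extended matrix is $C^{1/4}$ because $h_X=0$ at the wall. Hence $\nabla\Psi$ is continuous up to the boundary, except at the corners of the structure. At such a corner, $\Psi$ minus an affine function of $X$ vanishes on both sides of a sector of angle $3\pi/2$. Therefore $|\nabla\Psi|=O({\rm dist}^{-1/3})$ there.

\subsection{The two Lagrangians}
We define
\begin{align*}
K(U)&=\frac\delta2\int_{\Omega_h}|\nabla\Psi|^2=\frac\delta2\int_\Omega A\nabla u\cdot\nabla u,\\
\cL(U)&=K(U)+\frac{\mathfrak m}2\big({q_X}_{|\cI}\big)^2-\frac12\int_\cT(h-\heq)^2-\beta\int_\cE\sqrt{1+h_X^2},\\
\cL_0(U)&=\int_\cT\frac{q^2}{2h}-\frac12\int_\cT(h-\heq)^2 .
\end{align*}
By the Lax--Milgram theorem, $u\in H^1(\Omega)$ and $\cL$ extend holomorphically to a complex neighborhood in $\cY$ of each admissible pair. We call $\Phi$ an \emph{extension} of $\varphi$ if $\Phi-\varphi\theta\in H^1_0(\Omega)$. By \eqref{ell}, for any extension,
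\begin{equation}\label{Kprime}
K'(U)[(\xi,\varphi)]=\delta\int_\Omega\Big(A\nabla u\cdot\nabla\Phi+\frac12A'[\xi]\nabla u\cdot\nabla u\Big).
\end{equation}

\begin{lemma}\label{hadamard}
Let $U$ be admissible. Denote by $\psi$ and $k$ the values at $z=h$ of $\phi$ and of $\frac12\Psi_X^2-\frac12\Psi_z^2+h_X\Psi_X\Psi_z$. Then
\[
K'(U)[(\xi,\varphi)]=\int_\cT\big(k\,\xi-\delta\,\psi\,\partial_x\varphi\big).
\]
\end{lemma}
\begin{proof}
We return to $\Omega_h$ in \eqref{Kprime}. The first integrand becomes $\dv\big(\phi\,(\Phi_z,-\Phi_X)\big)$. The flux of this field is $-\psi\varphi_X\,dX$ at $z=h$ and zero elsewhere. The second integrand becomes $\mathbf T\cdot\nabla\vartheta$, where $\vartheta=Z'[\xi]$ and $\mathbf T=\big(-\Psi_X\Psi_z,\frac12\Psi_X^2-\frac12\Psi_z^2\big)$. The field $\mathbf T$ is divergence free and tangent to the vertical walls. Moreover $\vartheta=0$ on the bottom, while $\vartheta=\xi$ and $\mathbf T\cdot(-h_X,1)=k$ at $z=h$. We apply the divergence theorem. The corners do not contribute, since $\mathbf T=O({\rm dist}^{-2/3})$.
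\end{proof}

Let $V$ be the space of functions $\varphi$ such that $(\partial_x\varphi,\varphi)\in\cY$. For a fixed structure, we also require $\varphi$ to be constant on $\cI$.

\begin{definition}\label{def-sol}
A solution of the Euler system is a $C^1$ function $t\mapsto(U,P)\in\cY\times\R$ with the following properties. The pair $U$ is admissible, $h\in H^2(\cE)$ and $q\in V$. One has $\partial_th+\partial_xq=0$ and $\dot P=-\gamma_1P+\gamma_2q(t,r)$. Finally,
\begin{equation}\label{EL}
\frac d{dt}\cL'(U)[(0,\varphi)]+\cL'(U)[(\partial_x\varphi,0)]+P\varphi(r)=\int_\cE p\,\partial_x\varphi\qquad\text{for all }\varphi\in V.
\end{equation}
\end{definition}

\begin{proposition}
In this class, \eqref{EL} holds if and only if the pressure condition in \eqref{euler}, and \eqref{newton} in the floating case, hold after adding a function of $t$ to $\phi$. Smooth solutions of the shallow water model satisfy \eqref{EL} with $\cL_0$ in place of $\cL$.
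\end{proposition}
\begin{proof}
The pull-back of $\phi$ to $\Omega$, normalized to have mean zero, is $C^1$ in time with values in $H^1(\Omega)$. Hence $\psi$ is $C^1$ with values in $L^2$. The chain rule and the kinematic condition give $\mathsf P=-\delta\partial_t\psi+k-(h-H)$ at $z=h$. Put $\xi=\partial_x\varphi$. By Lemma \ref{hadamard}, \eqref{EL} reads
\[
\int_\cE\big(\mathsf P+\beta\kappa(h)-p-P\mathbf 1_{\cE_+}\big)\xi+\xi_w\Big(\int_\cI\mathsf P-\mathfrak m-\delta^2\mathfrak m\ddot h_w\Big)=0 .
\]
The functions $\xi$ are dense among the $L^2$ functions that have mean zero on $\cT$ and are constant on $\cI$ (zero on $\cI$ in the fixed case). This proves the first claim.

For the second claim, we integrate by parts on $\cE$, where the second equation of \eqref{model} cancels the integrand. The remaining terms depend only on $\varphi_{|\cI}$. Since $q=q_i-x\dot h_w$ on $\cI$, the choice $\varphi_{|\cI}=1$ gives the third equation of \eqref{model}, and $\varphi_{|\cI}=x$ gives \eqref{heave}.
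\end{proof}

We set $v=q/h$ and define, on $\cE$,
\begin{equation}\label{defB}
\cR(U)=k+\frac{v^2}2,\qquad B(U)=h-H+\frac{q^2}{2h^2}-\beta\kappa(h)-\cR(U).
\end{equation}
If $h\in H^2(\cE)$ and $\xi_w=0$, then $\cL'(U)[(\xi,0)]=-\int_\cE B(U)\xi$.

\section{Uniform estimates for the Lagrangian}\label{sec-lag}

In this section and the next, $C_0$ denotes constants that depend only on $c_0$. Constants denoted by $C$ may depend on all the data in Theorem \ref{main}, but not on $\delta$. We take $\delta$ so small that $\cE_\pm$ and $\cI$ have length at least $10+\sqrt\beta$ in the variable $X$.

We fix $a=c_0/4$. Two numbers $\eps,s\in(0,1)$, depending only on $c_0$, will be chosen in this order. We set
\[
c_*=s^2,\qquad \bar q^{\,2}=\min\big(c_0^{-3},\,s^2\sqrt\beta\big),
\]
so that $|q^0|\le\bar q$. The solutions will take their values in the convex sets
\[
\cO_t=\big\{U\in\cY\text{ real}:\ \|h-h^0(t)\|_\infty\le\eps,\ \ \|q-q^0(t)\|_\infty\le\eps\bar q,\ \ |h_X|_*\le s,\ \ |q_X|_*\le s\bar q\big\}.
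\]
Let $\cG$ be the set of complex $U\in\cY$ such that $\|(0,q)\|_\cY<4\bar q$ and $\|(h-\tilde h,0)\|_\cY<\eps$, for some real $\tilde h$ that satisfies $|\tilde h_X|_*\le1$ and \eqref{depth} with $c_0/2$.

We fix $\eps$ so small that the elements of $\cO_t$ satisfy \eqref{depth} and \eqref{subcrit} with $c_0/2$, and that on $\cG$ the real parts of $h$, $Z_y$, $1+h_X^2$ and $A$ are bounded below by $C_0^{-1}$. The functions $u$ and $\cL$ are holomorphic on $\cG$. This set contains the complex ball of radius $\min(\eps,\bar q)$ around each point of $\cO_t$. For complex $U$, we define $k$ through the formulas $\Psi_z=u_y/Z_y$ and $\Psi_X=u_X-Z_X\Psi_z$.

\subsection{Localization of the wall layer}
The shallow water stream function is $vZ$. We measure the deviation from it by $\rho=\nabla u-v\nabla Z$.

\begin{lemma}\label{layer}
There is $\sigma=\sigma(c_0)>0$ such that, for $U\in\cG$ and $X_0\in\R$,
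\begin{gather}
\|\nabla u\|_{L^2(\Omega\cap\{|X-X_0|<1\})}+\|\nabla u\|_{C^{1/4}(\overline D)}\le C_0\bar q,\label{ubound}\\
|\rho|\le C_0\big(|q_X|_*+\bar q\,|h_X|_*+\bar q\,e^{-\sigma d}\big)\quad\text{on }D\cup\{d\ge2\}.\label{rhobound}
\end{gather}
The map $\cR:\cG\to C^{1/4}(\overline\cE)$ is holomorphic, and
\begin{equation}\label{Rbound}
|\cR|_*\le C_0\bar q^{\,2},\qquad|\cR|\le C_0\bar q\,\big(|q_X|_*+\bar q\,|h_X|_*+\bar q\,e^{-\sigma d}\big).
\end{equation}
\end{lemma}
\begin{proof}
We apply Lemma \ref{weighted} to $u-q\theta$, with $F=-A\nabla(q\theta)$. Since $|F|\le C_0\bar q$, this gives the local $L^2$ bound. The Schauder estimate on balls of radius $a/8$ then gives \eqref{ubound}.

Above each of the three intervals, $w=u-vZ$ vanishes at the top and at the bottom. By \eqref{Afacts}, $A\nabla(vZ)=ve_2+v_XZAe_1$. The first term is divergence free, so
\[
\dv(A\nabla w)=\dv F_1,\qquad F_1=-v_XZAe_1 .
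\]
Let $\chi(X)$ be a cut-off function equal to $0$ for $d\le1/2$ and to $1$ for $d\ge1$. Then $\chi w\in H_0^1(\Omega)$ and
\[
\dv(A\nabla(\chi w))=\dv(\chi F_1+wA\nabla\chi)+(A\nabla w-F_1)\cdot\nabla\chi .
\]
The terms containing $\nabla\chi$ are supported in $\{d\le1\}$. By \eqref{ubound}, their $L^2$ norm is at most $C_0\bar q$. Lemma \ref{weighted}, followed by the Schauder estimate, gives
\[
|\nabla w|\le C_0\big(|v_X|_*+\bar qe^{-\sigma d}\big)\qquad\text{for }d\ge2.
\]
Now $\rho=\nabla w+v_XZe_1$ and $|v_X|_*\le C_0(|q_X|_*+\bar q|h_X|_*)$. This proves \eqref{rhobound} for $d\ge2$. On $D\cap\{d\le2\}$ it follows from \eqref{ubound}.

The map $U\mapsto\nabla u$ is holomorphic into $L^2(D)$ and bounded in $C^{1/4}(\overline D)$. By Cauchy's formula, it is holomorphic into $C^{1/4}(\overline D)$. Finally $\Psi_z=v+O(|\rho|)$ and $\Psi_X=O(|\rho|)$, which gives \eqref{Rbound}.
\end{proof}

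\subsection{Nonlinear estimates in the energy norm}
For real $W=(\xi,\varphi)\in\cY$, we define
\[
\|W\|_\cX^2=\int_\cT\xi^2+\int_\cE\xi_X^2+\min_\Phi\ \delta\int_\Omega|\nabla\Phi|^2,
\]
where $\Phi$ ranges over the extensions of $\varphi$. Integrating $\Phi_y$ in $y$ gives the first inequality below, and the choice $\Phi=\varphi\theta$ gives the second:
\begin{equation}\label{Xnorm}
C^{-1}\|\varphi\|_{L^2(\cT)}\le\|(0,\varphi)\|_\cX\le C\big(\|\varphi\|_{L^2(\cT)}+\|\varphi_X\|_{L^2(\cT)}\big).
\end{equation}
In particular $\|W\|_\cX\le C\|W\|_\cY$. Moreover $\|W\|_\cX$ controls $\xi_w$, $\varphi(r)$ and $\partial_x\varphi_{|\cI}$. We write $\|\cdot\|_{\cX'}$ for the associated norm of a linear or bilinear form on $\cY$.

\begin{lemma}\label{multi}
For $U\in\cO_t$ and $j=0,1,2$,
\[
\big\|\cL^{(2+j)}(U)[W_1,\dots,W_j,\cdot,\cdot]\big\|_{\cX'}\le C\prod_{i\le j}\|W_i\|_\cY .
\]
\end{lemma}
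\begin{proof}
By Cauchy's estimates, it suffices to bound $\cL''$ on $\cG$. Only $K''$ requires an argument. The derivatives of $A$ are supported in $D$, where $\nabla u$ is bounded. With $[\xi]=|\xi|+|\xi_X|+|\xi_w|$, they satisfy $|A'[\xi]|\le C[\xi]$ and $|A''[\xi,\tilde\xi]|\le C[\xi][\tilde\xi]$.

The derivative $u'$ of $u$ in the direction $\tilde W=(\tilde\xi,\tilde\varphi)$ is an extension of $\tilde\varphi$. It solves $\dv(A\nabla u')=-\dv(A'[\tilde\xi]\nabla u)$, so that $\sqrt\delta\|\nabla u'\|_{L^2(\Omega)}\le C\|\tilde W\|_\cX$. Differentiating \eqref{Kprime}, we find
\[
K''[W,\tilde W]=\delta\int_\Omega\Big((A\nabla u'+A'[\tilde\xi]\nabla u)\cdot\nabla\Phi+A'[\xi]\nabla u\cdot\nabla u'+\tfrac12A''[\xi,\tilde\xi]\nabla u\cdot\nabla u\Big).
\]
We take for $\Phi$ the minimal extension and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{consist}
If $U\in\cG$ and $|U_X|_*\le\Lambda\delta$, then $\|\cL'(U)-\cL_0'(U)\|_{\cX'}\le C(\Lambda)\sqrt\delta$.
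\end{lemma}
\begin{proof}
Lemma \ref{layer} gives $\delta\int_\Omega|\rho|^2\le C(\Lambda)\delta$. We may therefore replace $\nabla u$ by $v\nabla Z$ in \eqref{Kprime}, with an error at most $C(\Lambda)\sqrt\delta\|W\|_\cX$. Differentiating $A\nabla Z=e_2$ gives $A'[\xi]\nabla Z\cdot\nabla Z=-\partial_yZ'[\xi]$. The resulting expression is thus
\[
\delta\int_\Omega\Big(v\,\Phi_y-\frac{v^2}2\partial_yZ'[\xi]\Big)=\int_\cT\Big(v\varphi-\frac{v^2}2\xi\Big),
\]
which is the derivative of $\int_\cT q^2/(2h)$. The derivatives of the capillary and inertial terms are $O(\delta)$.
\end{proof}

\subsection{Concavity with respect to the surface height}
Let $\cN$ be the space of $\xi\in C^{1,1/4}(\overline\cE)$ with $\xi_X=0$ on $\partial\cE$, extended by zero on $\cI$. We give it the norm
\[
\|\xi\|_\cN=\|\xi\|_\infty+s^{-1}|\xi_X|_* .
\]
For $U\in\cO_t$ we consider, with Neumann conditions on $\partial\cE$, the operator
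\[
\cA_U\xi=\Big(1-\frac{q^2}{h^3}\Big)\xi-\beta\,\partial_X\big((1+h_X^2)^{-3/2}\xi_X\big).
\]
Lemma \ref{ode} applies to $\cA_U$ and to averages of such operators. The next lemma is where \eqref{kelvin} is used.

\begin{lemma}\label{absorb}
If $s=s(c_0)$ is small enough, the following holds. Let $U\in\cO_t$, and let $\cA$ be an average of operators $\cA_{\tilde U}$ with $\tilde U\in\cO_t$. Then
\[
\|\cA^{-1}\cR(U)\|_\cN\le\frac\eps4,\qquad\big\|\cA^{-1}\cR'(U)[(\xi,0)]\big\|_\cN\le\frac12\|\xi\|_\cN\quad\text{for }\xi\in\cN.
\]
\end{lemma}
\begin{proof}
Let $\|\xi\|_\cN=1$. For complex $|\lambda|<\eps$, the pair $(h+\lambda\xi,q)$ lies in $\cG$, and $|h_X+\lambda\xi_X|_*\le2s$. By \eqref{Rbound} and Cauchy's estimate, both $f=\cR(U)$ and $f=\cR'(U)[(\xi,0)]$ satisfy
\[
|f|_*\le C_0\bar q^{\,2},\qquad|f|\le C_0\bar q^{\,2}(s+e^{-\sigma d}).
\]
Parts (a) and (b) of Lemma \ref{ode} give
\[
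\|\cA^{-1}f\|_\cN\le C_0\bar q^{\,2}\big(s+\beta^{-1/2}+s^{-1}\beta^{-1/2}\big)\le C_0s,
\]
with $C_0$ independent of $s$. We choose $s$ such that $C_0s\le\eps/4$.
\end{proof}

\begin{proposition}\label{coercive}
There is $C_1>0$, independent of $\delta$ and $t$, such that for $U\in\cO_t$ the form $S=\cL''(U)$ satisfies
\begin{equation}\label{coer}
S[(0,\varphi),(0,\varphi)]-S[(\xi,0),(\xi,0)]+C_1\xi_w^2\ge C_1^{-1}\|(\xi,\varphi)\|_\cX^2 .
\end{equation}
\end{proposition}
\begin{proof}
Since $K$ is quadratic in $q$, the first term is at least $2K(h,\varphi)\ge C_0^{-1}\|(0,\varphi)\|_\cX^2$.

Let $(\cdot,\cdot)_\cA$ be the scalar product on $\cN$ given by the quadratic form of $\cA_U$. Set $\cJ\xi=\cA_U^{-1}\cR'(U)[(\xi,0)]$. By Lemma \ref{hadamard} and \eqref{defB},
\[
-S[(\xi,0),(\tilde\xi,0)]=(\xi-\cJ\xi,\tilde\xi)_\cA\qquad\text{for }\xi,\tilde\xi\in\cN .
\]
Hence $\cJ$ is symmetric for this scalar product. We transfer the bound of Lemma \ref{absorb} to it by an argument of Lax \cite{Lax}. If $\|\xi\|_\cA=1$, then $\|\cJ^n\xi\|_\cA^2\le\|\cJ^{2n}\xi\|_\cA$. For $n=2^j$ it follows that
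\[
\|\cJ\xi\|_\cA\le\|\cJ^n\xi\|_\cA^{1/n}\le\big(C\,2^{-n}\|\xi\|_\cN\big)^{1/n}\longrightarrow\tfrac12 .
\]
Thus $-S[(\xi,0),(\xi,0)]\ge\frac12\|\xi\|_\cA^2\ge C^{-1}\|(\xi,0)\|_\cX^2$ when $\xi_w=0$. In general we write $\xi=\xi\mathbf 1_\cE+\xi_w\mathbf 1_\cI$, and bound the terms containing $\xi_w$ by Lemma \ref{multi} and Young's inequality.
\end{proof}

\section{Existence and shallow water limit}\label{sec-limit}

\subsection{The linear energy estimate}
One estimate will give the uniform bounds, the convergence and the uniqueness.

\begin{lemma}\label{energy}
Let $\tilde V$ be a subspace of $V$. On $[t_0,t_1]\subset[0,T]$, consider $C^1$ families of pairs $W=(\xi,\varphi)\in\cY$ with $\varphi\in\tilde V$, of numbers $\Pi$, of symmetric bilinear forms $S$, and of linear forms $F$ with $F(t_0)=0$. Suppose that $S$ satisfies \eqref{coer} and $\|S\|_{\cX'}+\|\dot S\|_{\cX'}\le\Lambda$. With $\Gamma=S[W,\cdot]+F$, suppose that
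\begin{equation}\label{lin}
\begin{gathered}
\dot\xi+\partial_x\varphi=0,\qquad\dot\Pi=-\gamma_1\Pi+\gamma_2\varphi(r),\\
\dot\Gamma[(0,\tilde\varphi)]+\Gamma[(\partial_x\tilde\varphi,0)]+\Pi\tilde\varphi(r)=0\quad\text{for all }\tilde\varphi\in\tilde V.
\end{gathered}
\end{equation}
Then, with a constant independent of $\tilde V$,
\[
\|W(t)\|_\cX^2+\Pi(t)^2\le C(\Lambda)\Big(\|W(t_0)\|_\cX^2+\Pi(t_0)^2+\int_{t_0}^t\|\dot F\|_{\cX'}^2\Big).
\]
\end{lemma}
\begin{proof}
Write $W^1=(\xi,0)$ and $W^2=(0,\varphi)$. The choice $\tilde\varphi=\varphi$ gives $\dot\Gamma[W^2]-\Gamma[\dot W^1]=-\Pi\varphi(r)$. In this identity the two terms $S[\dot W^1,W^2]$ cancel, and we obtain
\[
\frac d{dt}\Big(\tfrac12S[W^2,W^2]-\tfrac12S[W^1,W^1]-F[W^1]\Big)=-\tfrac12\dot S[W,W]-\dot F[W]-\Pi\varphi(r).
\]
We add the derivative of $\frac12C_1\xi_w^2+\frac12\Pi^2$, which is at most $C(\|W\|_\cX^2+\Pi^2)$. The result follows from \eqref{coer}, Young's inequality and Gronwall's lemma.
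\end{proof}

\subsection{The approximate solution}
The height $h^0$ need not satisfy the contact angle condition, so we correct it. Let $\varsigma\in C_c^\infty(-1,1)$ equal $X^2/2$ near $0$. Set $w=0$ on $\cI$ and
\[
w(t,x)=\delta^2\sum_{e\in\partial\cE}\partial_xh^0(t,e)\,\varsigma\Big(\frac{x-e}\delta\Big)\ \text{ on }\cE,\qquad U^\ap=(h^0-\partial_xw,\ q^0+\partial_tw).
\]
Then $U^\ap\in\cY$, $q^\ap\in V$ and $\partial_th^\ap+\partial_xq^\ap=0$. The functions $U^\ap-U^0$, $U^\ap_X$, $U^\ap_{XX}$ and their time derivatives are uniformly $O(\delta)$. In particular, $U^\ap(t)\in\cO_t$ for small $\delta$.

The form $F^\ap=\cL'(U^\ap)-\cL_0'(U^0)$ vanishes for $t\le0$, and
\begin{equation}\label{Fapp}
\|\dot F^\ap\|_{\cX'}\le C\sqrt\delta .
\end{equation}
Indeed, Lemma \ref{consist} applies to $U^\ap+\lambda\dot U^\ap$ for $\lambda$ in a complex disc independent of $\delta$. Cauchy's estimate therefore bounds the time derivative of $(\cL'-\cL_0')(U^\ap)$ by $C\sqrt\delta$. The time derivative of $\cL_0'(U^\ap)-\cL_0'(U^0)$ is $O(\delta)$.

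\subsection{Proof of Theorem \ref{main}}
Let $M\ge1$ be a constant that will be fixed in Step 5. We write $C_M$ for constants that may depend on $M$, but not on $\delta$ or on the index $n$ below.

\medskip\noindent\textbf{Step 1: Choice of the approximation scheme.}
Let $V_n$ consist of the $\varphi\in V$ such that $\partial_x\varphi$ is, on each of $\cE_\pm$, a combination of the first $n$ Neumann eigenfunctions of $-\partial_x^2$. We look for
\[
U^n=(\heq-\partial_xm,\ \dot m),\qquad m(t)\in V_n,
\]
and for $P^n$, with $m=0$ and $P^n=0$ for $t\le0$. We impose the equation for $P$, and \eqref{EL} for $\varphi\in V_n$. By \eqref{coer}, this system can be solved for $\ddot m$ when $U^n$ is near $\cO_t$. It is thus a smooth ordinary differential equation. Let $T_n\le T$ be the largest time up to which the solution exists and satisfies
\begin{equation}\label{boot}
U^n(t)\in\cO_t,\qquad\|\dot U^n(t)\|_\cY\le M .
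\end{equation}
If $T_n<T$, then one of the five inequalities contained in \eqref{boot} is an equality at $T_n$.

\medskip\noindent\textbf{Step 2: High-norm boundedness.}
We drop the index $n$ and differentiate the system twice in time. This gives \eqref{lin} with $\tilde V=V_n$, $W=\ddot U$, $\Pi=\ddot P$, $S=\cL''(U)$ and
\[
F[(\xi,\varphi)]=\cL'''(U)[\dot U,\dot U,(\xi,\varphi)]-\int_\cE\ddot p\,\xi .
\]
The derivative of the first term is $2\cL'''(U)[\dot U,\ddot U,\cdot]+\cL^{(4)}(U)[\dot U,\dot U,\dot U,\cdot]$. Lemma \ref{multi} and \eqref{boot} give $\|\dot S\|_{\cX'}\le C_M$ and $\|\dot F\|_{\cX'}\le C_M(1+\|\ddot U\|_\cX)$. By Lemma \ref{energy} and Gronwall's lemma,
\begin{equation}\label{high}
\|\ddot U\|_\cX+\Big\|\frac{d^2}{dt^2}\cL'(U)\Big\|_{\cX'}\le C_M\qquad\text{for }t\le T_n .
\end{equation}

\medskip\noindent\textbf{Step 3: Passage to the limit for fixed $\delta$.}
The function $\varphi=\mathbf 1_\cE\partial_xh$ belongs to $V_n$ and vanishes at $r$. Set $\mathsf c=(1+h_X^2)^{-3/2}$. Then \eqref{EL} gives
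\[
\int_\cE\big(\beta\delta^2\mathsf c\,\partial_x^2h+k-h+H-p\big)\partial_x^2h=-\cL''(U)[\dot U,(0,\varphi)].
\]
Here $k$ is bounded, and the right-hand side is at most $C_M\|\partial_x^2h\|_{L^2(\cE)}$. Thus $h$ is bounded in $H^2(\cE)$, uniformly in $n$ and $t$. Next we differentiate \eqref{EL} in time and take $\varphi=\mathbf 1_\cE\partial_x\dot h$:
\[
\int_\cE\big(\beta\delta^2\partial_x(\mathsf c\,\partial_x\dot h)+\dot k-\dot h-\dot p\big)\partial_x^2\dot h=-\Big(\frac{d^2}{dt^2}\cL'(U)\Big)[(0,\varphi)].
\]
The function $\dot k$ is bounded, by Lemma \ref{layer}, Cauchy's estimate and \eqref{boot}. The product $\partial_x\mathsf c\,\partial_x\dot h$ is bounded in $L^2$. Using \eqref{high}, we conclude that $\dot h$ is bounded in $H^2(\cE)$. So is $\dot q$, because $\partial_x\dot q=-\ddot h$. These bounds depend on $\delta$.

Extend $(U^n,P^n)$ to $[T_n,T]$ with a constant time derivative. The functions $\dot U^n$ are bounded in $H^2(\cE)$ and uniformly Lipschitz in time with values in $L^2(\cT)$. The embedding $H^2\subset C^{1,1/4}$ is compact. Along a subsequence, we therefore have $T_n\to T_\infty$ and
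\begin{equation}\label{conv}
(U^n,P^n)\to(U,P)\quad\text{in }C^1\big((-\infty,T];\cY\times\R\big).
\end{equation}
Cosine series converge in $H^1$, so the limit satisfies \eqref{EL} for all $\varphi\in V$ and $t\le T_\infty$. It is a solution of the Euler system up to $T_\infty$. It satisfies \eqref{boot}, and $h,\dot h\in H^2(\cE)$.

By \eqref{high}, $\dot U$ and $\frac d{dt}\cL'(U)$ are $C_M$-Lipschitz in time, for the norms of $\cX$ and $\cX'$ respectively. Moreover,
\begin{equation}\label{qH2}
\|\partial_x\dot q\|_{L^2(\cT)}+\|\partial_X\partial_x\dot q\|_{L^2(\cE)}\le C_M .
\end{equation}

\medskip\noindent\textbf{Step 4: Low-norm convergence.}
Let $W=U-U^\ap$, $\Pi=P-P^0$ and
\[
\Gamma=\cL'(U)-\cL_0'(U^0)=S[W,\cdot]+F^\ap,\qquad S=\int_0^1\cL''(U^\ap+\tau W)\,d\tau .
\]
Subtracting the two Euler--Lagrange equations gives \eqref{lin} with $\tilde V=V$. Since $\cO_t$ is convex, Lemma \ref{energy} applies. With \eqref{Fapp}, it yields
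\begin{equation}\label{low}
\|U-U^\ap\|_\cX+|P-P^0|+\|\Gamma\|_{\cX'}\le C_M\sqrt\delta\qquad\text{for }t\le T_\infty .
\end{equation}

\medskip\noindent\textbf{Step 5: Improvement of the bounds.}
If $f$ is defined on $(-\infty,T_\infty]$ and $\dot f$ is $\Lambda$-Lipschitz, then $\|\dot f\|\le2\tau^{-1}\sup\|f\|+\Lambda\tau$ for all $\tau>0$. With $\tau=\delta^{1/4}$, we deduce from \eqref{low} that
\[
\|\dot q-\dot q^0\|_{L^2(\cT)}+\|\dot\Gamma\|_{\cX'}\le C_M\delta^{1/4}.
\]
Interpolation with \eqref{qH2} gives $\|\dot q-\dot q^0\|_\infty\le C_M\delta^{1/8}$. Estimate \eqref{qH2} also says that $\dot q_X$ is $O(\sqrt\delta)$ in $H^1(dX)$ on each interval, so $|\dot q_X|_*\le C_M\sqrt\delta$. Integrating in time, and recalling that $\dot h_w=-\partial_xq_{|\cI}$, we obtain
\begin{equation}\label{qgood}
\|(0,q-q^0)\|_\cY+\|(0,\dot q-\dot q^0)\|_\cY+|h_w-h_w^0|+|\dot h_w-\dot h_w^0|\le C_M\delta^{1/8}.
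\end{equation}

We turn to $h$ on $\cE$. Let $B=B(U)$. Its time derivative is
\begin{equation}\label{Bdot}
\dot B=\cA_U\dot h+\frac q{h^2}\dot q-\cR'(U)[\dot U]\in L^2(\cE).
\end{equation}
For $\xi\in C_c^\infty(\cE)$, the definition of $\Gamma$ and \eqref{lin} give
\[
\int_\cE(B-B^0)\xi=-\Gamma[(\xi,0)],\qquad\int_\cE(B-B^0)\partial_x\xi=\dot\Gamma[(0,\xi)].
\]
The forms $\Gamma$ and $\dot\Gamma$ are $O(\delta^{1/4})$, and $\dot\Gamma$ is $C_M$-Lipschitz in time. Lemma \ref{uloc} therefore applies to $B-B^0$ and to its time derivative:
\begin{equation}\label{Bgood}
\|B-B^0\|_\uloc+\|\dot B-\dot B^0\|_\uloc\le C_M\delta^{1/8}.
\end{equation}

Let $\cA$ be the average of the operators associated with the pairs $(h^\ap+\tau(h-h^\ap),q)\in\cO_t$, for $0\le\tau\le1$. By \eqref{defB},
\[
\cA(h-h^\ap)=\cR(U)+f,\qquad f=B-\Big(h^\ap-H+\frac{q^2}{2(h^\ap)^2}-\beta\kappa(h^\ap)\Big).
\]
By \eqref{qgood} and \eqref{Bgood}, $\|f\|_\uloc\le C_M\delta^{1/8}$. Lemma \ref{absorb} and Lemma \ref{ode}(c) yield
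\begin{equation}\label{hgood}
\|\mathbf 1_\cE(h-h^\ap)\|_\cN\le\eps/4+C_M\delta^{1/8}.
\end{equation}
With $\cJ$ as in the proof of Proposition \ref{coercive}, equation \eqref{Bdot} can be written
\[
({\rm Id}-\cJ)(\mathbf 1_\cE\dot h)=\cA_U^{-1}\Big(\dot B-\frac q{h^2}\dot q+\cR'(U)[(\dot h_w\mathbf 1_\cI,\dot q)]\Big).
\]
By \eqref{qgood} and \eqref{Bgood}, the bracket has norm $\|\cdot\|_\uloc$ at most $C+C_M\delta^{1/8}$, where $C$ does not depend on $M$. The operator $\cJ$ has norm at most $1/2$ on $\cN$. Therefore
\begin{equation}\label{Ugood}
\|\dot U\|_\cY\le M_0+C_M\delta^{1/8},\qquad\text{with $M_0$ independent of $M$.}
\end{equation}

We now fix $M=M_0+1$, and then take $\delta_0$ small. By \eqref{qgood}, \eqref{hgood} and \eqref{Ugood}, the limit $U$ satisfies all five inequalities in \eqref{boot} strictly at $T_\infty$. By \eqref{conv}, so does $U^n$ at $T_n$ for large $n$ in the subsequence. Hence $T_n=T$ for these $n$, and $T_\infty=T$. This proves the existence and the bounds in (i). Assertion (ii) follows from \eqref{low}.

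\medskip\noindent\textbf{Step 6: Uniqueness.}
Suppose that another solution $(\tilde U,\tilde P)$ agrees with $(U,P)$ up to a time $t_0\in[0,T)$. The inequalities that define $\cO_t$ are strict for $U$, so $\tilde U(t)\in\cO_t$ on some interval $[t_0,t_1]$ with $t_1>t_0$. We apply Lemma \ref{energy} with $W=\tilde U-U$, $\Pi=\tilde P-P$, $S=\int_0^1\cL''(U+\tau W)\,d\tau$ and $F=0$. The two solutions agree up to $t_1$, and hence up to $T$.

\medskip\noindent\textbf{Step 7: Optimality of the rate.}
Let $e\in\{-r,r\}$ and $(h_e,q_e)=U^0(t,e)$, with $q_e\ne0$. If (iii) fails, then $h^\delta-h^0\to0$ in $L^2(dX)$ along a sequence. We work on the subinterval of $\cE$ adjacent to $e$ that has length one in $X$, and translate it to a fixed position. There $h^\delta\to h_e$ in $C^1$, since $h^\delta$ is bounded in $C^{1,1/4}$. By \eqref{Bgood},
\[
k=h^\delta-H-\beta\kappa(h^\delta)-B\longrightarrow-\frac{q_e^2}{2h_e^2}<0
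\]
in the sense of distributions. The convergence is uniform, because $k$ is bounded in $C^{1/4}$. But $\Psi_z=0$ on the wall, so $k=\frac12\Psi_X^2\ge0$ at the contact point. This contradiction proves (iii).\qed

\subsection{The transmission problem with an entry condition}
\begin{proof}[Proof of Corollary \ref{cor}]
We extend the given solution in space and then in time, and we use the equations to define $p$. We denote the given solution by $(h,q,P_{\rm ch})$.

\emph{Extension in space.} Extend $h$ smoothly to the left of $-l$. For small $\eta>0$ set $L=l+1/\eta$. Choose a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ for $x\ge-l$ and to $0$ for $x\le-l-\eta$. Choose a smooth $\varrho$ of integral one, supported in $(-L,-l-\eta)$, with $0\le\varrho\le2\eta$. Define
\[
\tilde h=\chi h+(1-\chi)c_0^{-1}+\lambda(t)\varrho,\qquad\tilde q(t,x)=\int_x^l\partial_t\tilde h .
\]
The value $\tilde q(t,-l-\eta)=q(t,-l)+O(\eta)$ does not depend on $\lambda$. We take $\lambda(0)=0$ and $\dot\lambda=-\tilde q(t,-l-\eta)$, so that $\tilde q(t,-L)=0$. For $x\le-l$,
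\[
|\tilde q|\le|q(t,-l)|+O(\eta),\qquad h(t,-l)-O(\eta)\le\tilde h\le c_0^{-1}+O(\eta).
\]

\emph{Extension in time.} For a fixed structure, changing $H$ does not affect \eqref{model}, and it affects \eqref{euler} only through a function of $t$ added to $\phi$. We take for $H$ the mean of $\tilde h(0,\cdot)$ on $\cE$. Then $\tilde h(0,\cdot)=\heq-\partial_xm_0$, where $m_0$ is continuous, constant on $\cI$ and zero on $\partial\cT$. Extend $\tilde q$ smoothly to $t<0$ by a linear extension operator acting in $t$. Choose $\chi_1(t)$ and $\varrho_1(t)$ as above, with $0$ in place of $-l$ and a new small parameter $\eta_1$. Define
\[
\hat q=\chi_1\tilde q+\varrho_1\Big(m_0-\int_{-\infty}^0\chi_1\tilde q\,dt\Big),\qquad\hat h=\heq-\partial_x\int_{-\infty}^t\hat q\,dt .
\]
This pair is at rest for $t\le-1/\eta_1$ and equals $(\tilde h,\tilde q)$ for $t\ge0$. On $[-\eta_1,0]$ we have $\hat h=\tilde h(0)+O(\eta_1)$ and $|\hat q|\le|\tilde q(0)|+O(\eta_1)$. At earlier times $\hat q=O(\eta_1)$, and $\hat h$ is within $O(\eta_1)$ of a convex combination of $\heq$ and $\tilde h(0)$. If $\eta$ and then $\eta_1$ are small, \eqref{depth}, \eqref{subcrit} and \eqref{kelvin} hold with $c_0/2$ in place of $c_0$.

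\emph{The pressure.} Let $\hat P$ solve the last equation of \eqref{model}, starting from rest. The second and third equations, together with $p(t,-r)=0$, define a smooth $p$ that vanishes for $t\le-1/\eta_1$. Theorem \ref{main} applies after a translation in time. For $t\in[0,T]$ we have $p=0$ on $(-l,-r)$ and $p=P_{\rm ch}-\hat P$ on $\cE_+$. The last function solves $\dot p=-\gamma_1p$. We can therefore add it to $P^\delta$ and replace $p$ by zero in the chamber.
\end{proof}

\section{Instability in the absence of surface tension}\label{sec-unstable}

Lemma \ref{energy}, with $S=\cL''(U^\delta)$ and $F=0$, shows that the linearized flow around the solutions of Theorem \ref{main} is bounded in the energy norm, uniformly in $\delta$. We now show that this fails when $\beta=0$. The mechanism is the conservation of wave action \cite{BG} near a stagnation point.

Let the structure be fixed, and use the variables $\tau=t/\delta$ and $X$. Even reflection across the walls turns $\cE_-$ and $\cE_+$ into two circles. At the surface, let $\mathsf v=\phi_X$ and let $\mathfrak a=-\partial_z\mathsf P$ be the Taylor coefficient. Let $G$ be the Dirichlet--Neumann operator of $\Omega_h$. Denote by $\xi$ and $\Pi$ the variations of $h$ and $P$, and by $\omega$ the surface value of the variation of $\phi$. The linearization of \eqref{euler} takes the usual form (see \cite{LanBook})
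\begin{equation}\label{linww}
\begin{gathered}
\xi_\tau+(\mathsf v\xi)_X=G\omega,\qquad\omega_\tau+\mathsf v\omega_X+\mathfrak a\xi=-\Pi\mathbf 1_{\cE_+},\\
\Pi_\tau=-\delta\gamma_1\Pi+\delta\gamma_2\int_{\delta X\in\cE_+}G\omega\,dX .
\end{gathered}
\end{equation}

\begin{theorem}\label{unstable}
Let $\beta=0$, $c_0>0$ and $t_1<t_2$. Consider, for a sequence $\delta\to0$, solutions of \eqref{euler} on $[t_1,t_2]$ that are smooth after reflection. Assume that, uniformly in $\delta$ and $t$:
\begin{enumerate}
\item[(a)] \eqref{depth} holds, $|q|\le c_0^{-1}$ and $c_0\le\mathfrak a\le c_0^{-1}$;
\item[(b)] in the variable $X$, $h$ is bounded in $C^3(\overline\cE)$ and $q_X\to0$ in $C^2(\overline\cE)$;
\item[(c)] $|q_i|\ge c_0$.
\end{enumerate}
Then there is $c>0$ such that, for small $\delta$, the solution operator of \eqref{linww} from $t_1$ to $t_2$ has norm at least $c\,e^{c/\delta}$ on $L^2\times H^{1/2}\times\R$.
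\end{theorem}

\begin{proof}
By symmetry we may assume that $q_i\ge c_0$. We work at the wall $x=-r$, which we translate to $X=0$.

\medskip\noindent\textbf{Step 1: Compression at the contact point.}
We claim that $\mathsf v_X(t,0)\le-c_1<0$ for small $\delta$, uniformly in $t$. Since $h_X=0$ at the wall, $\mathsf v_X(t,0)$ is the value of $\Psi_{Xz}$ at the contact point.

If the claim fails, there are $\delta_j\to0$ and times $t_j$ along which the lower limit of these values is nonnegative. The domains are uniformly Lipschitz and $|\Psi|\le c_0^{-1}$. After extraction, the domains and the stream functions converge locally uniformly. By (b), reflection and Schauder estimates, the convergence is $C^2$ near the contact point. The limit $\Psi$ is bounded and harmonic. It vanishes on the bottom and equals a constant $q_*>0$ on the rest of the boundary. The limit domain lies in a horizontal strip, so the maximum principle gives $w=q_*-\Psi>0$ inside.

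At the contact point $w=0$, $\nabla w=0$ and $w_{XX}=-w_{zz}=0$. We use Serrin's corner lemma \cite[Lemma 1]{Ser}: if a positive harmonic function is $C^2$ up to a right-angle corner between a line and a $C^2$ curve, and vanishes at the corner, then its first or second derivative in any direction entering the domain is positive. The direction $(-1,-1)$ gives $w_{Xz}>0$. Thus $\Psi_{Xz}<0$, a contradiction.

Let $\tau_j=t_j/\delta$ now denote the two endpoints, $j=1,2$. Let $\chi(\tau,\alpha)$ be the flow of $\mathsf v$, with $\chi(\tau_1,\alpha)=\alpha$. It fixes $\alpha=0$, where $\partial_\tau\log\chi_\alpha=\mathsf v_X\le-c_1$. For each small $\delta$, there is therefore an open interval $J$ on the free surface, adjacent to the wall, such that
\begin{equation}\label{compress}
\chi_\alpha(\tau_2,\alpha)\le2e^{-c_1(t_2-t_1)/\delta}\qquad\text{for }\alpha\in J.
\end{equation}

\medskip\noindent\textbf{Step 2: Short waves.}
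We fix $\delta$. Set $\tilde\xi=\chi_\alpha\,\xi\circ\chi$, $\tilde\omega=\omega\circ\chi$ and $b=(\mathfrak a\circ\chi)/\chi_\alpha$. On each circle, $G$ is a pseudodifferential operator with the same principal symbol as $|\partial_X|$, and the interaction between the circles is smoothing. Hence \eqref{linww} becomes
\[
\tilde\xi_\tau=|\partial_\alpha|\tilde\omega+R_1\tilde\omega,\qquad\tilde\omega_\tau=-b\tilde\xi-\Pi\mathbf 1_{\cE_+},\qquad\Pi_\tau=-\delta\gamma_1\Pi+R_2\tilde\omega,
\]
where $R_1$ and $R_2$ are bounded on $L^2$. The energy $\int\big(b\tilde\xi^2+\tilde\omega(1+|\partial_\alpha|)\tilde\omega\big)d\alpha+\Pi^2$ shows that this system is well-posed in $L^2\times H^{1/2}\times\R$. We may use complex solutions.

Let $\vartheta=\int_{\tau_1}^\tau\sqrt b\,d\tau$. Let $f$ solve the ordinary differential equation
\[
(b^{-1/2}f)_\tau+b^{-1/2}f_\tau=i\vartheta_\alpha f,\qquad f(\tau_1)=f_1\in C_c^\infty(J)\setminus\{0\}.
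\]
Then $b^{-1/2}|f|^2$ is independent of $\tau$. For large $\lambda$, we take the even extensions of
\[
\tilde\omega=\lambda^{-1}f\,e^{i(\lambda^2\alpha+\lambda\vartheta)},\qquad\tilde\xi=-b^{-1}\tilde\omega_\tau,
\]
and $\Pi=0$. By nonstationary phase, $|\partial_\alpha|\tilde\omega=-i\tilde\omega_\alpha+O(\lambda^{-1})$ in $L^2$ on the physical surface. Both $\tilde\xi_\tau$ and $-i\tilde\omega_\alpha$ equal
\[
(\lambda+\vartheta_\alpha)f\,e^{i(\lambda^2\alpha+\lambda\vartheta)}+O(\lambda^{-1}).
\]
The system therefore holds up to $O(\lambda^{-1})$ in the energy space, and the exact solution with the same initial data is within $O(\lambda^{-1})$ of this one.

As $\lambda\to\infty$, the square of the initial norm tends to a limit that is at most $C(c_0)\|f_1\|_{L^2}^2$. On the other hand,
\[
\|\xi(\tau_2)\|_{L^2}^2\longrightarrow\int_J\frac{|f|^2}{b\chi_\alpha}(\tau_2)\,d\alpha=\int_J\frac{|f_1|^2}{\sqrt{\mathfrak a(\tau_1)}}\;\frac{d\alpha}{\sqrt{\big((\mathfrak a\circ\chi)\chi_\alpha\big)(\tau_2)}} .
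\]
The result follows from \eqref{compress} and (a).
\end{proof}

\appendix
\section{Some technical estimates}

\begin{lemma}\label{weighted}
Let $A$ be complex symmetric, with $|A|\le C_0$ and ${\rm Re}\,A\ge C_0^{-1}$. There is $\sigma=\sigma(c_0)>0$ such that, if $w\in H_0^1(\Omega)$ and $\dv(A\nabla w)=\dv F+f$, then for all $X_0$,
\[
\int_\Omega e^{-2\sigma|X-X_0|}|\nabla w|^2\le C_0\int_\Omega e^{-2\sigma|X-X_0|}\big(|F|^2+|f|^2\big).
\]
\end{lemma}
\begin{proof}
Test the equation with $e^{-2\sigma|X-X_0|}\bar w$ and take the real part. On each vertical segment, $\int|w|^2dy\le4a^2\int|w_y|^2dy$. This inequality controls the term containing $f$. It also allows us to absorb the derivative of the weight when $\sigma$ is small.
\end{proof}

\begin{lemma}\label{ode}
Let $\cA\xi=\mathsf a\xi-\beta(\mathsf c\xi_X)_X$ on $\cE$, with Neumann conditions. Suppose that $\mathsf a,\mathsf c\ge C_0^{-1}$ and $|\mathsf a|_*+|\mathsf c|_*\le C_0$. Then $\xi=\cA^{-1}f$ satisfies:
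\begin{enumerate}
\item[(a)] $\|\xi\|_\infty\le C_0(f_1+f_2\beta^{-1/2})$, if $|f|\le f_1+f_2e^{-\sigma d}$ with constants $f_1,f_2\ge0$;
\item[(b)] $|\xi_X|_*\le C_0\beta^{-1/2}|f|_*$;
\item[(c)] $\|\xi\|_\infty+|\xi_X|_*\le C(c_0,\beta)\|f\|_\uloc$.
\end{enumerate}
\end{lemma}
\begin{proof}
On each component of $\cE$, the Green function satisfies
\[
|\mathsf G(X,X')|\le C_0\beta^{-1/2}e^{-|X-X'|/(C_0\sqrt\beta)},\qquad\int\mathsf G(X,X')\mathsf a(X')\,dX'=1 .
\]
The identity expresses $\cA1=\mathsf a$. For the bound, rescale to $\beta=1$, so that the interval has length at least one. Test the equation for $\mathsf G$ with $e^{2\nu|X-X'|}\mathsf G$, for small $\nu$. Then $w=e^{\nu|X-X'|}\mathsf G$ satisfies $\|w\|_{H^1}^2\le C_0w(X')$, and the embedding $H^1\subset L^\infty$ gives $|w|\le C_0$.

This proves (a) and the bound on $\|\xi\|_\infty$ in (c). The equation then bounds $\|(\mathsf c\xi_X)_X\|_\uloc$. Each unit interval contains a point where $|\xi_X|\le2\|\xi\|_\infty$, and (c) follows.

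For (b), let $|f|_*=1$ and $\eta=\min(1,\beta^{1/8})$. Let $J$ be an interval of length $\sqrt\beta$ in $X$, and let $X_0\in J$. The two properties of $\mathsf G$ and the H\"older continuity of $f/\mathsf a$ give
\[
|\xi-(f/\mathsf a)(X_0)|\le C_0\eta\quad\text{on }J.
\]
By the equation, $|(\mathsf c\xi_X)_X|\le C_0\eta/\beta$. Moreover, $J$ contains a point where $|\xi_X|\le C_0\eta\beta^{-1/2}$. Hence $|\mathsf c\xi_X|\le C_0\eta\beta^{-1/2}$ everywhere. By interpolation, the $C^{1/4}$ seminorm of $\mathsf c\xi_X$ is at most $C_0\eta\beta^{-5/8}\le C_0\beta^{-1/2}$.
\end{proof}

\begin{lemma}\label{uloc}
Let $\delta$ be small and $w\in L^2(\cE)$. Suppose that, for all $\xi\in C_c^\infty(\cE)$,
\[
\Big|\int_\cE w\,\xi\Big|\le\Lambda\delta^{1/4}\|(\xi,0)\|_\cX,\qquad\Big|\int_\cE w\,\partial_x\xi\Big|\le\Lambda\|(0,\xi)\|_\cX .
\]
Then $\|w\|_\uloc\le C\Lambda\delta^{1/8}$.
\end{lemma}
\begin{proof}
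By duality, it suffices to bound $\int_\cE wf$ for $f\in C_c^\infty(J)$, where $J\subset\cE$ has length $\delta$ in $x$ and $\int f^2dx=\delta^{-1}$. Note that $\int|f|\,dx\le1$.

Choose an interval $J'$ of length $\lambda=\delta^{1/4}$ with $J\subset J'\subset\cE$. Let $\varrho\in C_c^\infty(J')$ be a rescaled copy of a fixed nonnegative function, with integral one. We write
\[
f=\partial_x\xi+\Big(\int f\,dx\Big)\varrho,\qquad\xi\in C_c^\infty(J'),\quad|\xi|\le2.
\]
By \eqref{Xnorm}, $\|(0,\xi)\|_\cX\le C(\sqrt\lambda+\sqrt\delta)$. Moreover $\|(\varrho,0)\|_\cX\le C\lambda^{-1/2}$. Therefore
\[
\Big|\int_\cE wf\Big|\le C\Lambda\big(\sqrt\lambda+\delta^{1/4}\lambda^{-1/2}\big)\le C\Lambda\delta^{1/8}.\qedhere
\]
\end{proof}

\end{document}
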